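\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Half}{{\mathbb H}}
\newcommand{\form}{{\cal E}}
\newcommand{\core}{{\cal D}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Rouse dynamics and natural parametrization for $SLE_{8/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a reversible evolution of $SLE_{8/3}$ driven by white noise
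with respect to natural length. It is the scaling limit of the Langevin
dynamics of a chain of beads whose equilibrium is given by $SLE_{8/3}$.
The mean square displacement of a bead in time $\tau$ is shown to be
asymptotic to $c\,\tau^{3/5}$. This is the law predicted by de Gennes'
dynamical scaling for a self-avoiding polymer in the plane.
\end{abstract}

\section{Introduction}

A long polymer in a good solvent is described by critical exponents of
two kinds. Static exponents concern its shape at one instant, and
dynamical exponents concern the rate at which that shape changes. In the
plane, the shape is believed to be given at large scales by the
Schramm-Loewner evolution $SLE_{8/3}$ \cite{LSWsaw}. This paper is about
the corresponding dynamics.

We begin with an informal account of the standard model, which goes back
to Rouse \cite{Rouse}. The polymer is a chain of beads $B_k$ with
equilibrium density $\rho$. Each bead has its own Brownian motion $W_k$,
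and
\begin{equation}\label{rouse}
 dB_k(\tau)=\tfrac12\,\nabla_k\log\rho\,(B(\tau))\,d\tau+dW_k(\tau).
\end{equation}
Suppose that $N$ consecutive beads typically have diameter $N^\nu$. In
time $\tau$, the noise moves their center of mass by about
$\sqrt{\tau/N}$. De Gennes \cite{dG} argued that this part of the chain
relaxes when the two lengths agree, that is, when
$\tau\approx N^{1+2\nu}$, and that this remains true in the presence of
self-avoidance. One bead should then have mean square displacement of
order $\tau^{2\nu/(1+2\nu)}$. For the planar value $\nu=3/4$ the
prediction is
\begin{equation}\label{prediction}
 \E\,|B_0(\tau)-B_0(0)|^2\approx\tau^{3/5}.
\end{equation}
Equivalently, it takes time $R^{10/3}$ to move distance $R$.

To make sense of \eqref{rouse} for a continuous curve, one must know how
many beads each arc represents. This is the purpose of the natural
parametrization of $SLE$, for which Lawler \cite{Law} proposed several
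definitions. It was constructed in \cite{LS,LZ}, and it has since been
identified with Minkowski content \cite{LR} and with an exact Hausdorff
measure \cite{OAI,ZhanHaus}. It is the limit of the number of steps for
loop-erased random walk \cite{LV} and for percolation \cite{HLS}. All of
these results describe a curve at rest. They allow us to pose two
questions about a curve in motion.
\begin{itemize}
\item Can naturally parametrized $SLE_{8/3}$ be moved by independent
noise at each of its points while keeping its law?
\item Does the prediction \eqref{prediction} hold when the equilibrium is
$SLE_{8/3}$?
\end{itemize}
Theorem \ref{main} answers both affirmatively. We cut the curve into arcs
of natural length one, put a bead at the center of mass of each, and run
\eqref{rouse} for the resulting law. After rescaling, with no adjustment
of the noise, the chain converges to a self-similar evolution of the
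whole curve. The relation \eqref{prediction} holds as an asymptotic
equality up to a positive constant factor.

The argument of de Gennes readily gives an upper bound. The lower bound
is the real issue. A fractal curve comes close to itself on every scale,
and each near contact obstructs the motion. If the mobility were reduced
by a fixed factor on every scale, the exponent would change and the
rescaled chain would be frozen. To exclude this we prove that the $L^2$
gradient is closable with respect to $SLE_{8/3}$.

The usual proof of closability \cite{AR} uses regularity of the measure
under the addition of deterministic functions. This is available for the
Gaussian string of Funaki \cite{Funaki} and for the planar Edwards measure
\cite{AHRZ}. In both cases the curve is locally Brownian and crosses
itself. We know of no such regularity for $SLE$. Conformal deformations
do preserve the measure class, but they alter natural length. The beads
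then have to slide along a curve of dimension $4/3$, which cannot be done
at finite speed. A diffusion preserving $SLE$ has recently been
constructed by Cai \cite{Cai} from the Weil--Petersson geometry of
conformal weldings. It is a different evolution, and it does not follow
the beads. On the physics side, Wiese \cite{Wiese} verified the scaling
relation of de Gennes to all orders of perturbation theory.

Our approach is to find hinges in the curve. Consider a point at which
the past and the future lie locally in two disjoint wedges of angle
$3\pi/4$. By conformal restriction, the probability of seeing this down
to scale $\eps$ near a given point is of order $\eps^{5/3}$. Since
$5/3<2$, a second moment estimate shows that $SLE_{8/3}$ has such points.
The two sides of such a point are independent, and there is room to
rotate one against the other. Four hinges form a mechanical linkage,
which moves a bounded part of the curve and fixes the rest. The motion
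has finite speed, preserves natural length, and on average respects the
null sets of $SLE$. Copies of it at all places and scales are enough for
closability.

Hinges are relatives of the bridge points of Alberts and Duminil-Copin
\cite{AD}, for which the wedges are half-planes and no rotation is
possible. The motion is a continuous analogue of the pivot algorithm
\cite{MS}. To pass from motions to closability we use two ideas from
analysis, the tangent space of a measure \cite{BBS} and test plans
\cite{AGS}.

We should say what is not proved. Our equilibrium is $SLE_{8/3}$ by
definition, and we do not show that any lattice walk converges to it. We
also do not prove that the dynamics is ergodic.

Section \ref{defsec} defines the dynamics and states the results, and
Section \ref{prelsec} collects two tools. In Section \ref{proofsec} the
main theorem is deduced from closability. The linkage is constructed in
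Section \ref{hingesec}, and closability is proved in Section
\ref{closesec}.

\section{Rouse dynamics}\label{defsec}

\subsection{Two-sided $SLE_{8/3}$}

We use $s,t$ for natural length along the curve and $\sigma,\tau$ for
physical time. Let $\gamma:\R\to\C$ be two-sided whole-plane $SLE_{8/3}$
from $\infty$ to $\infty$ through $\gamma(0)=0$. Its past is whole-plane
$SLE_{8/3}(2)$ from $\infty$ to $0$. Given the past, its future is chordal
$SLE_{8/3}$ from $0$ to $\infty$ in $\C\setminus\gamma(-\infty,0]$. The
curve is simple and its law is rotation invariant. It is parametrized so
that the $(4/3)$-dimensional Minkowski content of $\gamma[s,t]$ is $t-s$
for all $s<t$. Write
\[ S_\lambda\omega(t)=\lambda^{-3/4}\,\omega(\lambda t),\qquad
   \theta_s\omega(t)=\omega(s+t)-\omega(s). \]
We use the following known facts.
\begin{itemize}
\item $S_\lambda\gamma$ and $\theta_s\gamma$ have the law of $\gamma$
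\cite[Corollary 4.7]{ZhanLoop}.
\item $\E|\gamma(1)|^p<\infty$ for all $p>0$ \cite{ZhanHolder}. By
Kolmogorov's criterion, $\sup_{|t|\le K}|\gamma(t)|$ then has all moments.
\item The $\sigma$-algebra $\bigcap_{r>0}\sigma\{\gamma(t):0\le t\le r\}$
is trivial \cite[Proposition 3.15]{HY}.
\end{itemize}

The polymer should be free to move in the plane, so we let $m$ be the
$\sigma$-finite law of $x+\gamma$ on $C(\R,\C)$, where $x$ is chosen
according to area measure. It is invariant under translations, rotations
and the shifts $\omega\mapsto\omega(s+\cdot)$. The map $S_\lambda$
multiplies it by a constant.

\subsection{The gradient form}

Let $H=L^2(\R,\C)$, regarded as a real Hilbert space, and write
$\ip{\omega}{h}=\Re\int\omega\bar h\,dt$. Let $V_0$ be the space of bounded
functions in $H$ with compact support. For $\eps>0$, let $\Pi_\eps$
replace a function by its averages on the blocks $[k\eps,(k+1)\eps)$, and
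let $V_\eps=\Pi_\eps V_0$. We take $\Pi_0$ to be the identity.

A {\em cylinder function} and its gradient are given by
\[ F(\omega)=f(\ip{\omega}{h_1},\ldots,\ip{\omega}{h_n}),\qquad
   \nabla F(\omega)=\sum_j\partial_jf\;h_j\in H, \]
where $h_j\in V_0$ and $f$ is a bounded $C^1$ function with bounded
derivative. If $g\in V_\eps$ is real and $\int g=1$, then $\int\omega g$ is
distributed under $m$ according to area measure. For $\eps\ge0$, let
$\core_\eps$ consist of the cylinder functions with $h_j\in V_\eps$ that
vanish outside a finite union of sets $\{|\int\omega g|\le R\}$, with $g$
of this kind. Define
\[ \form(F,G)=\frac12\int\ip{\nabla F}{\nabla G}\,dm,\qquad
   \form(F)=\form(F,F). \]

\begin{theorem}\label{closable}
The gradient is closable. That is, if $F_n\in\core_0$, $F_n\to0$ in
$L^2(m)$, and $\nabla F_n\to G$ in $L^2(m;H)$, then $G=0$.
\end{theorem}

Granting this, we can define the dynamics; see \cite[Chapter 1]{FOT} for
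the general theory. The closure of $\core_\eps$ in $L^2(m)$ is the space of
square integrable functions of $\Pi_\eps\omega$. By the chain rule, the
closure of $(\form,\core_\eps)$ is a Dirichlet form on this space. Let
$P^\eps_\tau$ be its semigroup, extended by zero on the orthogonal
complement.

Choose $\chi_n\in C^1_c(\C)$ with $0\le\chi_n\uparrow1$ and
$\int|\nabla\chi_n|^2\to0$, and let $F_n=\chi_n(\int\omega g)$. The spectral
theorem gives $\|F_n-P^\eps_\tau F_n\|_2^2\le\tau\form(F_n)\to0$. Hence
$P^\eps_\tau1=1$. The semigroup commutes with translations of the plane, so
it is given by Markov kernels that do the same.

\begin{definition}
The {\em Rouse dynamics} $X^\eps_\tau=X^\eps(\cdot,\tau)$ is the Markov
process with these kernels started from $\Pi_\eps\gamma$. We write $X=X^0$.
The {\em bead chain} is $B_k(\tau)=X^1(k,\tau)$, $k\in\Z$.
\end{definition}

Thus, for $0=\tau_0<\cdots<\tau_n$ and $F_j\in\core_\eps$,
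\begin{equation}\label{fdd}
 \int_\C\E\Big[\prod_{j=0}^nF_j(x+X^\eps_{\tau_j})\Big]dx
 =\int F_0\,P^\eps_{\tau_1}\big(F_1\,P^\eps_{\tau_2-\tau_1}(F_2\cdots)\big)\,dm.
\end{equation}
Viewed modulo translations, $X^\eps$ is stationary and reversible. For
$\eps=1$ the form is $\frac12\int\sum_k|\nabla_kF|^2\,dm$, where $\nabla_k$
is the gradient in the position of bead $k$. This is the standard meaning
of \eqref{rouse} when $\rho$ is not known to be smooth.

\subsection{The dynamical exponent}

\begin{theorem}\label{main}
The field $X(t,\tau)$ has a continuous version, and the following hold.
\begin{enumerate}
\item[(a)] For $\lambda>0$, $s\in\R$ and $\sigma\ge0$, the fields
\[ \lambda^{-3/4}X(\lambda t,\lambda^{5/2}\tau),\qquad
   X(s+t,\sigma+\tau)-X(s,\sigma) \]
have the same law as $X$. In particular, for each $\tau$ the curve
$X_\tau$ is a translate of a naturally parametrized $SLE_{8/3}$.
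\item[(b)] As $\lambda\to\infty$, the field
$\lambda^{-3/4}B_{\lfloor\lambda t\rfloor}(\lambda^{5/2}\tau)$ converges in
law to $X$, uniformly on compact sets.
\item[(c)] There are Brownian motions $W_\tau(h)$, $h\in V_0$, in the
filtration of $X$, which are linear in $h$ and have variance
$\tau\|h\|^2$, such that
\[ \ip{X_\tau-X_0}{h}=W_\tau(h)+A_\tau(h), \]
where $A(h)$ has stationary increments and $\E[A_\tau(h)^2]=o(\tau)$ as
$\tau\to0$.
\item[(d)] For every $p>0$ there is a $c_p\in(0,\infty)$ such that
$\E|X(t,\tau)-X(t,0)|^p=c_p\,\tau^{3p/10}$ for all $t,\tau$, and
\[ \E|B_0(\tau)-B_0(0)|^p\sim c_p\,\tau^{3p/10},\qquad\tau\to\infty. \]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (c) is the continuum form of \eqref{rouse}. The process $W$ is
integrated space-time white noise. The term $A$ is the integrated force,
and it has zero quadratic variation.
\end{remark}

The exponent does not depend on our choice of unit mobility. Let $a$ be a
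measurable, translation invariant function of the bead positions, whose
values are symmetric operators on $\Pi_1H$ with $c^{-1}\le a\le c$. Define
$B^a$ in the same way as $B$, using the form
$\frac12\int\ip{\nabla F}{a\nabla F}\,dm$ on $\core_1$.

\begin{corollary}\label{mobility}
As $\tau\to\infty$, $\E|B^a_0(\tau)-B^a_0(0)|^2\asymp\tau^{3/5}$.
\end{corollary}

\section{Some preliminaries}\label{prelsec}

\subsection{Conformal restriction}

Let $D$ be a simply connected domain with two marked prime ends $a,b$, and
fix a conformal map onto $\Half$ sending them to $0,\infty$. Let $\mu_D$ be
the law of chordal $SLE_{8/3}$ from $a$ to $b$, modulo reparametrization.
For $V\subset D$, let $q_D(V)$ be the probability that the Brownian
excursion in $D$ from $a$ to $b$ stays in $V$.

We call a relatively closed set $A\subset D$ a {\em hull} if its image in
$\Half$ is bounded, is bounded away from $0$, and has connected union with
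$\R$. For every hull,
\begin{equation}\label{restriction}
 \mu_D\{\eta\cap A=\emptyset\}=q_D(D\setminus A)^{5/8}.
\end{equation}
See \cite[Theorem 6.1 and Proposition 4.1]{LSWrest} and \cite{Virag}. If
this number is positive, the conditioned curve is $SLE_{8/3}$ in the
component of $D\setminus A$ joining $a$ to $b$. The analogous statement
holds for the excursion.

A hull is {\em dyadic} if its image is a finite union of dyadic squares.
The events $\{\eta\cap A=\emptyset\}$, with $A$ dyadic, are closed under
intersection and determine any finite measure on simple curves in $D$
from $a$ to $b$. This follows from \cite[Lemma 3.2]{LSWrest} by
approximating hulls from outside.

\subsection{A zero-one law}

\begin{lemma}\label{recur}
If $\Prob\{\gamma\in E\}>0$, then with probability one $S_\lambda\gamma\in E$
for arbitrarily small rational $\lambda>0$.
\end{lemma}

\begin{proof}
Let $E'$ be the event in question. It has probability at least
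$\Prob\{\gamma\in E\}$ and is invariant under rational scalings. Since
$\theta_sS_\lambda=S_\lambda\theta_{\lambda s}$, the probability of
$E'\triangle\theta_s^{-1}E'$ is the same for all rational $s>0$. It tends
to zero with $s$, as one sees by approximating $1_{E'}$ by continuous
functions. Hence it is zero.

Approximate $E'$ by an event depending on $\gamma$ restricted to $[-K,K]$,
with $K$ an integer. Shifting by $K$ and then scaling gives an equally
good approximation that depends only on $[0,r]$, for any prescribed
$r>0$. Thus $E'$ agrees almost surely with an event in the germ
$\sigma$-algebra, which is trivial.
\end{proof}

\section{Proof}\label{proofsec}

Here we prove Theorem \ref{main} and Corollary \ref{mobility}, assuming
Theorem \ref{closable}.

Since $\|S_\lambda h\|^2=\lambda^{-5/2}\|h\|^2$ for $h\in H$, composition with
$S_\lambda$ multiplies the ratio $\form(F)/\|F\|_2^2$ by $\lambda^{-5/2}$. It
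maps $\core_{\eps/\lambda}$ onto $\core_\eps$. Therefore,
\begin{equation}\label{scaling}
 \lambda^{-3/4}X^\eps(\lambda t,\lambda^{5/2}\tau)
 \quad\mbox{has the law of}\quad X^{\eps/\lambda}(t,\tau).
\end{equation}
The shifts preserve $m$, $\core_0$ and $\form$. Together with stationarity,
these observations give (a).

\subsection{Upper bounds}

The first lemma is proved by the method of Davies \cite{Davies}.

\begin{lemma}\label{gauss}
If $\eps\ge0$ and $h\in V_\eps$, then
\[ \E\exp\ip{X^\eps_\tau-X^\eps_0}{h}\le e^{\tau\|h\|^2/2}. \]
\end{lemma}

\begin{proof}
Let $\psi=n\tanh(\ip{\omega}{h}/n)$. Multiplication by $e^{\pm\psi}$
preserves the domain of the form, and
\[ \form(e^{-\psi}u,e^\psi u)
 =\frac12\int\big(\|\nabla u\|^2-u^2\|\nabla\psi\|^2\big)\,dm
 \ge-\frac12\|h\|^2\|u\|_2^2. \]
By differentiating $\|e^{-\psi}P^\eps_\tau u\|_2^2$ in $\tau$, we find that
$e^{-\psi}P^\eps_\tau e^\psi$ has norm at most $e^{\tau\|h\|^2/2}$. Test this
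on $f=1\{|\int\omega g|\le R\}$ and let $n\to\infty$. Fatou's lemma gives
\[ \E\Big[e^{\ip{X^\eps_\tau-X^\eps_0}{h}}
   \int f(x+X^\eps_0)\,f(x+X^\eps_\tau)\,dx\Big]
   \le\pi R^2\,e^{\tau\|h\|^2/2}. \]
The inner integral is the common area of two disks of radius $R$ whose
centers do not depend on $R$. Divide by $\pi R^2$ and let $R\to\infty$.
\end{proof}

\begin{lemma}\label{moments}
For each $p\ge1$ there is a $c$ such that for all $\eps\ge0$,
\begin{align*}
 \|X^\eps(t,\tau)-X^\eps(s,\tau)\|_p&\le c\,(|t-s|+\eps)^{3/4},\\
 \|X^\eps(t,\sigma+\tau)-X^\eps(t,\sigma)\|_p&\le c\,\tau^{3/10}.
\end{align*}
\end{lemma}

\begin{proof}
The first bound follows from stationarity and the moments of $\gamma$. For
the second, let $I$ be an interval containing $t$, which is a union of
blocks if $\eps>0$. By Lemma \ref{gauss}, the average of $X^\eps$ over $I$
moves in time $\tau$ by at most $c\,(\tau/|I|)^{1/2}$ in $L^p$.

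If $\eps>\tau^{2/5}$, take $I$ to be one block, and the bound follows.
Otherwise take $\tau^{2/5}\le|I|\le2\tau^{2/5}$. The average moves by at
most $c\,\tau^{3/10}$. At both times it is within
$c\,|I|^{3/4}\le c'\,\tau^{3/10}$ of the value at $t$, by the first bound.
\end{proof}

Kolmogorov's criterion now gives a continuous version of $X$. It also
gives tightness of the fields $X^\eps$, $0<\eps\le1$, after linear
interpolation in $t$. The interpolation changes them by an amount that
tends to zero in probability, uniformly on compact sets, as $\eps\to0$.

\subsection{Convergence of the bead chain}

If $F\in\core_0$, then $F^\eps=F\circ\Pi_\eps$ is in $\core_\eps$. As
$\eps\to0$, the functions $F^\eps$ and $\nabla F^\eps$ converge pointwise and
boundedly to $F$ and $\nabla F$. For $\eps\le1$, they vanish outside a fixed
set of the form
\[ \Big\{|\omega(0)|\le K+K\sup_{|t|\le K}|\omega(t)-\omega(0)|\Big\}, \]
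which has finite measure. Hence $F^\eps\to F$ in the Hilbert norm
$(\form(F)+\|F\|_2^2)^{1/2}$.

Let $R^\eps=\int_0^\infty e^{-\tau}P^\eps_\tau\,d\tau$. For $u\in L^2(m)$, the
function $R^\eps u$ lies in the closure of $\core_\eps$ for that norm and
satisfies
\[ \form(R^\eps u,v)+\int(R^\eps u)\,v\,dm=\int uv\,dm,\qquad v\in\core_\eps. \]
So $R^\eps u$ is the orthogonal projection of $R^0u$ onto this closure. By
the previous paragraph, $R^\eps\to R^0$ strongly. For $\tau>0$, the operator
$P^\eps_\tau$ is obtained from $R^\eps$ by applying the function
$r\mapsto e^{-\tau(1/r-1)}$, which is continuous on $[0,1]$. Thus
$P^\eps_\tau\to P^0_\tau$ strongly.

It follows that the right side of \eqref{fdd}, evaluated at
$F_0^\eps,\ldots,F_n^\eps$, converges to its value for $\eps=0$. These
integrals determine the law of a continuous field that vanishes at
$(0,0)$. By tightness, $X^\eps$ converges in law to $X$. In view of
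\eqref{scaling}, this is (b).

\subsection{The noise}

Fix $h\in V_0$ with $\|h\|=1$, and let $Y_\tau=\ip{X_\tau-X_0}{h}$. Lemma
\ref{gauss} implies $\E Y_\tau^2\le\tau$ and $\E Y_\tau^4\le c\tau^2$.

\begin{lemma}\label{variance}
As $\tau\to0$, $v_\tau(X_0):=\tau^{-1}\E[Y_\tau^2\mid X_0]$ converges to $1$
weakly in $L^2$.
\end{lemma}

\begin{proof}
For $F,G\in\core_0$, expanding the square and using \eqref{fdd} gives
\begin{multline*}
 \lim_{\tau\to0}\frac1\tau\int\E\Big[G(x+X_0)\,
 \big(F(x+X_\tau)-F(x+X_0)\big)^2\Big]dx\\
 =2\form(F,FG)-\form(F^2,G)=\int G\,\|\nabla F\|^2\,dm.
\end{multline*}
Suppose $G$ vanishes unless both $|\ip{\omega}{h}|$ and $|\int_0^1\omega|$ are
at most $R$. Choose $F$ equal to $\ip{\omega}{h}$ wherever both are at most
$R+1$. By Lemma \ref{gauss}, the increment of $F$ above equals $Y_\tau$ on
the support of $G$, except on an event of probability $O(e^{-c/\tau})$.
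Therefore $\int Gv_\tau\,dm\to\int G\,dm$.

The functions $v_\tau$ are translation invariant and are bounded in
$L^2(\Prob)$. Any weak limit $v$ satisfies $\int G\,(v-1)\,dm=0$ for all $G$
as above, and so $v=1$.
\end{proof}

In particular, $r(\tau):=1-\tau^{-1}\E Y_\tau^2$ tends to zero. Part (c) is
a form of Fukushima's decomposition. We prove it directly, using
antisymmetry under time reversal as in \cite{DFGW}.

Let $\delta$ be a negative power of $2$, and let
$b_\delta(X_0)=\E[Y_\delta\mid X_0]$. For $\tau$ a multiple of $\delta$, define
\[ A^\delta_\tau=\sum_{0\le j<\tau/\delta}b_\delta(X_{j\delta}),\qquad
   W^\delta_\tau=Y_\tau-A^\delta_\tau. \]
Then $W^\delta$ is a martingale and $\E(W^\delta_\tau)^2\le\tau$. Reversing
time on $[0,\tau]$ changes the sign of $Y_\tau$ and adds
$b_\delta(X_\tau)-b_\delta(X_0)$ to $A^\delta_\tau$. Since
$\|b_\delta(X_0)\|_2\le\sqrt\delta$, reversibility gives
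$|\E[Y_\tau A^\delta_\tau]|\le\sqrt{\tau\delta}$. Hence,
\begin{equation}\label{force}
 \E(A^\delta_\tau)^2=\E(W^\delta_\tau)^2-\E Y_\tau^2+2\,\E[Y_\tau A^\delta_\tau]
 \le\tau\,r(\tau)+2\sqrt{\tau\delta}.
\end{equation}

If $\delta<\delta'$, then $W^{\delta'}-W^\delta$ is a martingale with
stationary increments on the multiples of $\delta'$. Its first increment
is $A^\delta_{\delta'}-\E[A^\delta_{\delta'}\mid X_0]$. By \eqref{force},
\[ \E(W^{\delta'}_\tau-W^\delta_\tau)^2
   \le\tau\big(r(\delta')+2\sqrt{\delta/\delta'}\big). \]
Letting first $\delta$ and then $\delta'$ tend to zero, we see that
$W^\delta_\tau$ is Cauchy in $L^2$ for each dyadic $\tau$. The limit $W$ is a
martingale and an additive functional of $X$, and
\begin{equation}\label{zeroenergy}
 \E(Y_\tau-W_\tau)^2\le\tau\,r(\tau).
\end{equation}

Let $G$ be bounded, continuous and translation invariant. Using the
martingale property, then \eqref{zeroenergy}, and then reversibility, we
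get, as $\delta\to0$,
\begin{align*}
 \E[G(X_0)W_\tau^2]
 &=\delta\sum_{0\le j<\tau/\delta}\E[G(X_0)\,v_\delta(X_{j\delta})]+o(1)\\
 &=\E\Big[v_\delta(X_0)\;\delta\sum_{0\le j<\tau/\delta}G(X_{j\delta})\Big]+o(1).
\end{align*}
The Riemann sums converge in $L^2$, so by Lemma \ref{variance} the limit is
$\tau\,\E G(X_0)$. Thus $\E[W_\tau^2\mid X_0]=\tau$.

By \eqref{zeroenergy} and the fourth moment bound for $Y$, the variables
$W_\delta^2/\delta$ are uniformly integrable. It follows that, for real $u$,
\[ \E[e^{iuW_\delta}\mid X_0]=1-\tfrac12u^2\delta+o(\delta)\quad\mbox{in }L^1. \]
Telescoping over $\tau/\delta$ steps gives
$\E[e^{iuW_\tau}\mid X_0]=e^{-u^2\tau/2}$. By the Markov property, $W$ has
Gaussian increments independent of the past of $X$. It therefore extends
to a Brownian motion, and \eqref{zeroenergy} extends to all $\tau$. The
construction is linear in $h$. This proves (c).

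\subsection{Lower bounds}

Let $c_p=\E|X(0,1)-X(0,0)|^p$, which is finite by Lemma \ref{moments}. If
$c_p=0$, then by (a) the field $X$ would not depend on $\tau$, contradicting
Lemma \ref{variance}. The identity in (d) follows from (a). The asymptotic
formula follows from (b) with $\lambda=\tau^{2/5}$, since Lemma
\ref{moments} gives uniform integrability. This proves Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{mobility}]
The new form is comparable to $\form$, so it is closable and the process is
constructed as before. Lemmas \ref{gauss} and \ref{moments} hold with
different constants, which gives the upper bound.

For any closed form and its semigroup, the spectral theorem and the
relation $1-e^{-x}\asymp x/(1+x)$ give
\[ \int F\,(F-P_\tau F)\,dm\asymp
   \inf_G\big\{\|F-G\|_2^2+\tau\form(G)\big\}. \]
So the left side has the same order for the two bead dynamics. Take
$F=\chi(B_0/L)$, where $L=\tau^{3/10}$ and $\chi\in C^1_c(\C)$ is nonzero. By
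\eqref{fdd}, the left side is comparable to
$\E[L^2\wedge|B_0(\tau)-B_0(0)|^2]$, and likewise for $B^a$. For $B$ this is
of order $L^2$, by (b) and (d).
\end{proof}

\section{Hinges}\label{hingesec}

In this section we work with chordal $SLE_{8/3}$ in an arbitrary simply
connected domain $(D,a,b)$. Constants may depend on the domain. Our goal
is the following.

\begin{proposition}\label{linkage}
There exist $\alpha_0>0$ and a random family of simple curves $\eta_\alpha$,
$|\alpha|\le\alpha_0$, from $a$ to $b$ in $D$, with these properties.
\begin{enumerate}
\item[(i)] If $\alpha$ is uniform and independent of the family, then the
law of $\eta_\alpha$ has a density in $L^2(\mu_D)$.
\item[(ii)] Each $\eta_\alpha$ consists of five consecutive arcs. The first
and last do not depend on $\alpha$. The other three are images of fixed
compact arcs under rigid motions that depend smoothly on $\alpha$.
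\item[(iii)] Every point strictly between the first and last arcs has a
velocity with positive imaginary part.
\end{enumerate}
\end{proposition}

\subsection{A chain of five domains}

After a translation and dilation, $D$ contains the rectangle
$Q=[0,5]\times[-3,3]$. Choose two disjoint arcs in $D\setminus Q$. The first
joins the top of $Q$ to the part of $\partial D$ that lies to the left when
traveling from $a$ to $b$. The second joins the bottom of $Q$ to the part
on the right. Let $U$ be $D$ with these arcs and the top and bottom of $Q$
removed.

Then $D\setminus U$ is a hull, so $\mu_U\le c\,\mu_D$. Each vertical segment
across $Q$ separates $a$ from $b$ in $U$, with $a$ on its left. We write
$q=q_U$.

Let $C=\{z\ne0:|\arg z|<3\pi/8\}$ and
\[ (z_1^*,z_2^*,z_3^*,z_4^*)=(1,\;2,\;3-i/10,\;4-i/10). \]
Our parameters are $z=(z_1,\ldots,z_4)$ and
$\varphi=(\varphi_1,\varphi_2,\varphi_3)$, with $|z_j-z_j^*|<10^{-3}$ and
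$|\varphi_j|<10^{-3}$. Define parallelograms
\[ D_j=(z_j+e^{i\varphi_j}C)\cap(z_{j+1}-e^{i\varphi_j}C),\qquad j=1,2,3. \]
Let $D_0$ be the union of $Q\cap(z_1-C)$ with the component of
$U\setminus Q$ adjacent to $a$. Let $D_4$ be the union of $Q\cap(z_4+C)$
with the component adjacent to $b$. Inside $Q$, the five domains are
separated by the vertical lines through the points $z_j$.

Set $z_0=a$ and $z_5=b$, and mark $D_j$ at $z_j$ and $z_{j+1}$. Let
$\Lambda_{z,\varphi}$ be the law of the concatenation of five independent
curves with laws $\mu_{D_0},\ldots,\mu_{D_4}$. This measure is singular to
$\mu_U$, since the curve passes through four given points. We will show
that its average over $z$ is absolutely continuous.

To do so we open the hinges slightly. Write $\Delta(w,r)$ for the open disk
of radius $r$ about $w$. For fixed $\varphi$ and small $\eps$, let
\[ \Omega_\eps(z)=\bigcup_{j=0}^4D_j\ \cup\ \bigcup_{j=1}^4\Delta(z_j,\eps). \]
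This domain is simply connected, and its complement in $U$ is a hull.
Inside $\Delta(z_j,1/4)$ it consists of a small disk and two sectors of
angle $3\pi/4$.

\subsection{Estimates for the excursion}

\begin{lemma}\label{estimates}
Uniformly in $\varphi,z,z'$ and small $\eps$,
\begin{align}
 q(\Omega_\eps(z))&\ge c^{-1}\,\eps^{32/3},\label{one}\\
 q(\Omega_\eps(z)\cap\Omega_\eps(z'))&\le
   c\,\eps^{64/3}\prod_{j=1}^4|z_j-z_j'|^{-8/3}.\label{two}
\end{align}
\end{lemma}

\begin{proof}
The excursion is an $h$-transform of Brownian motion. The function $h$ is
bounded above and below on the disks $\Delta(z_j,1/2)$, so there the
excursion and Brownian motion are comparable up to constants. In a sector
of angle $3\pi/4$, the relevant harmonic functions are
$r^{\pm4/3}\cos(4\theta/3)$.

Using these functions and Harnack's inequality, we see that the excursion
travels from the axis of a sector at radius $1/4$ to the middle of the arc
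at radius $2\eps$ with probability at least $c\,\eps^{4/3}$. It passes to the
middle of the opposite sector with probability at least $c$, and it goes
out to radius $1/4$ with probability at least $c\,\eps^{4/3}$. All other
parts of the journey have probability bounded below. There are four
hinges, and \eqref{one} follows.

For the upper bound, kill the excursion when it leaves $\Omega_\eps(z)$. Let
$\eps\le s\le s'\le1/4$. From any point on one side of the annulus
$\{s<|w-z_j|<s'\}$, the probability of reaching the other side is at most
\begin{equation}\label{cross}
 c\,(s/s')^{4/3}.
\end{equation}
To see this, we may assume that $s'\ge8s$. Start an attempt at radius
$s'/2$ for an inward crossing, or at radius $2s$ for an outward crossing,
and stop it when it leaves the annulus. By the sector estimate, it
succeeds with probability at most $c\,(s/s')^{4/3}$. It is killed with
probability bounded below, so the expected number of attempts is bounded.
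This gives \eqref{cross}.

Now consider a path in $\Omega_\eps(z)\cap\Omega_\eps(z')$, and let
$r=|z_j-z_j'|$. The path must visit both $\Delta(z_j,\eps)$ and
$\Delta(z_j',\eps)$. If $r\ge4\eps$, it does the following in order.
\begin{itemize}
\item It reaches $\Delta(z_j,2r)$ from outside $\Delta(z_j,1/4)$.
\item It reaches one of the two $\eps$-disks, and then moves to distance
$r/2$ from its center.
\item It reaches the other $\eps$-disk, and then moves to distance $r/2$
from its center.
\item It leaves $\Delta(z_j,1/4)$.
\end{itemize}
By the strong Markov property and \eqref{cross}, applied for $z$ or $z'$ as
appropriate, these steps have conditional probability at most
\[ c\,r^{4/3}\,(\eps/r)^{16/3}\,r^{4/3}=c\,\eps^{16/3}\,r^{-8/3}. \]
If $r<4\eps$, one inward and one outward crossing about $z_j$ give
$c\,\eps^{8/3}$, which implies the same bound. The steps for hinge $j$ are
completed before the path first enters $\Delta(z_{j+1},1/4)$. We may
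therefore multiply the four bounds, which gives \eqref{two}.
\end{proof}

\begin{lemma}\label{factor}
If $A$ is a hull in $U$ containing none of $z_1,\ldots,z_4$, then
\[ \lim_{\eps\to0}\frac{q(\Omega_\eps(z)\setminus A)}{q(\Omega_\eps(z))}
   =\prod_{j=0}^4q_{D_j}(D_j\setminus A). \]
\end{lemma}

\begin{proof}
The ratio is the probability that the excursion in $\Omega_\eps$ avoids $A$.
Let $k_\eps$ be the Martin kernel of $\Omega_\eps$ with pole at $b$, and let
$k^{(j)}$ be that of $D_j$ with pole at $z_{j+1}$. When working in $D_j$, we
normalize them to agree at a fixed interior point.

Any subsequential limit of $k_\eps$ in $D_j$ is positive and harmonic. By
the boundary Harnack principle, it vanishes on the boundary away from the
two marked points. (For $D_0$ and $D_4$, boundary statements are understood
after a conformal map to a disk.) If $j=0$, it also vanishes at $a$.

If $j\ge1$, the limit is bounded near $z_j$. Indeed, the arc
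$D_j\cap\partial\Delta(z_j,1/4)$ separates $z_j$ from $b$ in $\Omega_\eps$. The
functions $k_\eps$ are uniformly bounded on this arc, so the maximum
principle applies. In all cases the limit is $k^{(j)}$. By the boundary
Harnack principle again, $k_\eps/k^{(j)}\to1$ uniformly on $D_j$ outside any
neighborhood of the hinges.

Fix a small $s>0$. The $j$th {\em long piece} of the excursion starts at
its first visit to $D_j\cap\partial\Delta(z_j,s)$, or at $a$ if $j=0$. It ends
on reaching $\Delta(z_{j+1},s)$, or at $b$ if $j=4$. Given its starting point,
this piece converges in total variation, as $\eps\to0$, to the corresponding
piece of the $k^{(j)}$-process in $D_j$. The convergence is uniform in the
starting point, because the ratio of the kernels tends to one.

As $s\to0$, the probability that the limiting piece avoids $A$ tends to
$q_{D_j}(D_j\setminus A)$, again uniformly in the starting point. Here we use
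that the avoidance probability for the $k^{(j)}$-process is a ratio of
harmonic functions vanishing on the boundary near $z_j$. By the strong
Markov property, the probability that all five long pieces avoid $A$ tends
to the stated product as $\eps\to0$ and then $s\to0$.

It remains to consider the pieces in between. Fix $\rho<1/4$ smaller than
the distance from $A$ to the hinges. To meet $A$, the piece starting at
$x\in D_j\cap\partial\Delta(z_{j+1},s)$ must first return to the arc
$D_j\cap\partial\Delta(z_{j+1},\rho)$. This has probability $u(x)/k_\eps(x)$,
where $u$ is the bounded harmonic function beyond that arc which equals
$k_\eps$ on the arc and vanishes on $\partial\Omega_\eps$. Let $d$ be the distance
from $x$ to $\partial D_j$. For small $\eps$,
\[ u(x)\le c\,d/s,\qquad k_\eps(x)\ge c^{-1}\,s^{-4/3}\,d/s, \]
with $c$ independent of $s$. So the probability is $O(s^{4/3})$.
\end{proof}

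\subsection{Absolute continuity}

\begin{lemma}\label{ac}
For each $\varphi$, the measure $\int\Lambda_{z,\varphi}\,dz$ has a density in
$L^2(\mu_U)$, with norm bounded uniformly in $\varphi$.
\end{lemma}

\begin{proof}
By conformal restriction, the measure $\int\mu_{\Omega_\eps(z)}\,dz$ has
density
\[ f_\eps(\eta)=\int\frac{1\{\eta\subset\Omega_\eps(z)\}}
   {q(\Omega_\eps(z))^{5/8}}\,dz \]
with respect to $\mu_U$. The union of two hulls is a hull. Hence
\eqref{restriction} and Lemma \ref{estimates} give
\begin{align*}
 \int f_\eps^2\,d\mu_U
 &=\iint\left[\frac{q(\Omega_\eps(z)\cap\Omega_\eps(z'))}
    {q(\Omega_\eps(z))\,q(\Omega_\eps(z'))}\right]^{5/8}dz\,dz'\\
 &\le c\iint\prod_{j=1}^4|z_j-z_j'|^{-5/3}\,dz\,dz'<\infty.
\end{align*}
Let $f$ be a weak limit of $f_\eps$ in $L^2(\mu_U)$ along a sequence
$\eps\to0$.

Let $A$ be a dyadic hull in $U$. For almost every $z$, no hinge lies on
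$\partial A$. If some hinge lies in the interior of $A$, then the probability
of avoiding $A$ is zero under $\Lambda_{z,\varphi}$, and also under
$\mu_{\Omega_\eps(z)}$ for small $\eps$. Otherwise, Lemma \ref{factor} and
\eqref{restriction} give
\[ \mu_{\Omega_\eps(z)}\{\eta\cap A=\emptyset\}\longrightarrow
   \prod_{j=0}^4q_{D_j}(D_j\setminus A)^{5/8}
   =\Lambda_{z,\varphi}\{\eta\cap A=\emptyset\}. \]
By bounded convergence, $f\mu_U$ and $\int\Lambda_{z,\varphi}\,dz$ agree on all
these events. They are therefore equal.
\end{proof}

\subsection{Moving the links}

\begin{proof}[Proof of Proposition \ref{linkage}]
For $j=1,2,3$, let $e_j=z_{j+1}-z_j$ and $w_j=e^{-i\varphi_j}e_j$. Then
\begin{equation}\label{links}
 D_j=z_j+e^{i\varphi_j}\big(C\cap(w_j-C)\big),\qquad
 \sum_{j=1}^3e^{i\varphi_j}w_j=z_4-z_1.
\end{equation}
At $(z,\varphi)=(z^*,0)$ we have $e_1=e_3=1$ and $e_2=1-i/10$. In particular,
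$e_2$ and $e_3$ are linearly independent over $\R$. By the implicit function
theorem, the second equation in \eqref{links} locally determines
$\varphi_2,\varphi_3$ as smooth functions of
\[ y=(z_1,z_4,w_1,w_2,w_3),\qquad\alpha=\varphi_1. \]
Thus $(y,\alpha)$ are smooth coordinates near $(z^*,0)$. Restrict them to a
small compact product neighborhood, in which $|\alpha|\le\alpha_0$.

Choose $y$ uniformly. Given $y$, take independent $SLE_{8/3}$ curves in
$D_0$, in $D_4$, and in each $C\cap(w_j-C)$ from $0$ to $w_j$. None of these
domains depends on $\alpha$. Put the last three curves into position by the
rigid motions in \eqref{links}, and let $\eta_\alpha$ be the concatenation.
Then (ii) holds. Given $(y,\alpha)$, the curve has law $\Lambda_{z,\varphi}$.
The Jacobian of the change of coordinates is bounded, so (i) follows from
Lemma \ref{ac} and $\mu_U\le c\,\mu_D$.

Use a dot for the derivative in $\alpha$. By \eqref{links},
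$e_1+\dot\varphi_2e_2+\dot\varphi_3e_3=0$. At the base point this gives
$\dot\varphi_3=-1$, so we may assume that $\dot\varphi_3<0$ throughout.

A point $\zeta$ of the first moving arc has velocity $i(\zeta-z_1)$. Its
imaginary part $\Re(\zeta-z_1)$ is positive unless $\zeta=z_1$. On the third
moving arc, the imaginary part is $\dot\varphi_3\Re(\zeta-z_4)$, which is
positive unless $\zeta=z_4$. On the middle arc it is an affine function of
$\Re\zeta$ that is positive at $z_2$ and $z_3$. Since
$\Re z_2\le\Re\zeta\le\Re z_3$ there, (iii) follows.
\end{proof}

\section{Closability}\label{closesec}

We now prove Theorem \ref{closable}. Let $\cal N$ be the set of all
$G\in L^2(m;H)$ that arise as in its statement. Choose a sequence $G_k$ that
is dense in $\cal N$, and define the {\em tangent space}
\[ T(\omega)=\{\xi\in H:\ip{G_k(\omega)}{\xi}=0\mbox{ for all }k\}. \]
Every $G\in\cal N$ is orthogonal to $T(\omega)$ for almost every $\omega$.

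Let $\Phi(\omega)=L\omega+x$ be a translation, rotation, shift or scaling. It
preserves $\core_0$ and multiplies $m$ by a constant, and $L$ is bounded and
invertible on $H$. If $G\in\cal N$, then $L^*G\circ\Phi\in\cal N$ by the chain
rule. Applying this to $\Phi$ and its inverse gives
\begin{equation}\label{covariance}
 T(\Phi\omega)=L\,T(\omega)\quad\mbox{for almost every }\omega.
\end{equation}

For a complex number $u$ with $|u|=1$, let $E(t,r,K,u)$ be the set of
$\omega$ for which some $\xi\in T(\omega)$ satisfies
\begin{equation}\label{bump}
 |\xi|\le\frac Kr\,1_{[t-r,t+r]},\qquad\Big|\int\xi-u\Big|\le\frac1{10}.
\end{equation}
The functions satisfying \eqref{bump} form a weakly compact set. So
$\omega\in E(t,r,K,u)$ exactly when
$\sum_k2^{-k}(|\ip{G_k(\omega)}{\xi}|\wedge1)$ has infimum zero over a
countable dense subset of them. This shows that the condition is jointly
measurable in $(t,\omega)$.

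\begin{lemma}\label{onevector}
There exist $r,K$ such that $m(E(0,r,K,u))>0$ for every $u$.
\end{lemma}

\begin{proof}
Fix $G\in\cal N$. Passing to a subsequence, choose $F_n\in\core_0$ so that
\[ M=\|G\|^2+\sum_n\big(F_n^2+\|\nabla F_n-G\|^2\big) \]
is in $L^1(m)$. Condition on the past $\omega(t)$, $t\le0$. The future is then
$SLE_{8/3}$ in $D=\C\setminus\omega(-\infty,0]$, and for almost every past $M$
is integrable with respect to $\mu_D$.

Take the family $\eta_\alpha$ of Proposition \ref{linkage} in $D$. By (i),
for almost every $\alpha$ the curve $\eta_\alpha$ can be parametrized by
Minkowski content. Fix one such $\alpha$, and transport its parametrization
to the whole family by the rigid motions in (ii). Rigid motions preserve
content, so this is the natural parametrization for almost every $\alpha$.

Attach the past, and call the resulting curve $\omega_\alpha$. Its velocity
$\xi_\alpha=\partial_\alpha\omega_\alpha$ is bounded and has compact support,
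both uniformly in $\alpha$. By (iii), $\int\xi_\alpha\ne0$.

By (i) and the Cauchy--Schwarz inequality,
$\int M(\omega_\alpha)^{1/2}\,d\alpha<\infty$ with probability one. We may
therefore let $n\to\infty$ in
\[ F_n(\omega_{\alpha_2})-F_n(\omega_{\alpha_1})
   =\int_{\alpha_1}^{\alpha_2}\ip{\nabla F_n(\omega_\alpha)}{\xi_\alpha}\,d\alpha, \]
using dominated convergence. The left side tends to zero for almost all
$\alpha_1,\alpha_2$. Hence $\ip{G(\omega_\alpha)}{\xi_\alpha}=0$ for almost every
$\alpha$.

The family does not depend on $G$, so this holds for all the $G_k$ at once.
In other words, $\xi_\alpha\in T(\omega_\alpha)$. Dividing $\xi_\alpha$ by
$|\int\xi_\alpha|$, we see that $\omega_\alpha$ lies in the union of the sets
$E(0,r,K,u)$, where $r,K$ are positive integers and $u$ ranges over a fixed
finite $(1/10)$-net of the circle. By (i), this union has positive
conditional probability for almost every past. So one of the sets has
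positive measure. Rotation invariance and \eqref{covariance} give the result
for every $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closable}]
Take $r,K$ from Lemma \ref{onevector}, and let $u\in\{1,i\}$. By
\eqref{covariance} for translations and Fubini's theorem, $E(0,r,K,u)$
agrees up to a null set with an event depending only on
$\omega-\omega(0)$. This event has positive probability for $\gamma$.

By \eqref{covariance} for scalings, $S_\lambda\omega\in E(0,r,K,u)$ implies
$\omega\in E(0,\lambda r,K,u)$ almost everywhere. Indeed, one replaces $\xi$ by
$\lambda^{-1}\xi(\cdot/\lambda)$. Lemma \ref{recur} now shows that almost every
$\omega$ lies in $E(0,r',K,u)$ for arbitrarily small rational $r'$. By shift
invariance and Fubini's theorem, for almost every $\omega$ the same is true
of $E(t,r',K,u)$ for almost every $t$.

Let $G\in\cal N$. Fix such an $\omega$ for which $G(\omega)$ is orthogonal to
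$T(\omega)$. Let $t$ be a Lebesgue point of the function $G(\omega)\in H$ at
which the preceding property holds for both values of $u$, and let $g$ be
the value of $G(\omega)$ there. If $\xi\in T(\omega)$ satisfies \eqref{bump}
with radius $r'$, then
\[ \Big|\Re\Big(\bar g\int\xi\Big)\Big|
   \le\frac K{r'}\int_{t-r'}^{t+r'}|G(\omega)(s)-g|\,ds. \]
The right side tends to zero with $r'$. Therefore
$|\Re(\bar gu)|\le|g|/10$ for both $u=1$ and $u=i$, which forces $g=0$. Hence
$G=0$.
\end{proof}

\end{document}
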